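\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\hG}{\widehat G}
\newcommand{\hF}{\widehat F}
\newcommand{\sbar}{{\overline\sigma}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Mir}{Mir}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Coh}{Coh}
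\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Weil}{Weil}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Whittaker models and the integral cohomology of shtukas for $\GL_n$}
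\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Whittaker coinvariants of the compactly supported cohomology of the
stacks of $\GL_n$-shtukas on an affine curve, modulo any power of an odd prime
$\ell\neq p$, with any number of legs and any ramification: they are the cohomology of the
tautological bundles on the derived stack of global Langlands parameters. This is the
Whittaker case of a conjecture of Zhu, and a global form of the local Langlands
correspondence in families that needs no hypothesis on the residual representation.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{top derivative} $M\mapsto M^{(n)}$, or functor of Whittaker coinvariants,
is what makes it possible to put the representations of $\GL_n$ over a local field into
$\ell$-adic families. Helm~\cite{H} showed that the top derivative of each block of
$\cInd_N^G\Psi$ is free of rank one over the integral Bernstein center. He used this to
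reduce the existence of the families of~\cite{EH} to a conjectural description of that
center by Galois deformation rings, which was later proved by Helm and Moss~\cite{HM}.
In current language, $\cInd_N^G\Psi$ corresponds to the structure sheaf of the stack of
local parameters, and the center is the ring of functions on this stack.

The reason for building these families was global. Emerton~\cite{E} found them in the
cohomology of modular curves, and one expects the integral cohomology of any Shimura
variety, or any stack of shtukas, to be the coherent cohomology of such families over a
stack of global parameters. Over function fields this has been made precise by
Zhu (\cite{Z}, section 4.7). Let $U=X\setminus S$ be an affine curve over $\FF_q$, and let
$\Loc$ be the derived stack of $n$-dimensional representations of its Weil group.
A representation $V$ of $\GL_n^I$ defines both a vector bundle on $\Loc$ and a sheaf on the
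tower of shtukas with legs indexed by $I$ and level at $S$. If one imposes the Whittaker
condition at each place of $S$, the local contributions to Zhu's formula become structure
sheaves, and the prediction is
\begin{equation}\label{eq:intro}
H^j_c(\Sht_{I,V})^{(n)}\;\cong\;\bigoplus_{\sbar}H^j(\Loc_{\sbar},V).
\end{equation}
Here $\sbar$ runs over the semisimple residual representations of the geometric fundamental
group, and $\Loc_\sbar$ is the corresponding open and closed substack of $\Loc$.

Our aim is to prove~\eqref{eq:intro} modulo every power of an odd prime $\ell\neq p$,
compatibly with the action of $I$ copies of the Weil group (Theorem~\ref{thm:main}).
The ramification may be wild, $\ell$ and $p$ may be smaller than $n$, and $\sbar$ may be
reducible. In the reducible case the left side contains Eisenstein classes, while on the
right $\Loc_\sbar$ can have excess dimension and stabilizers that are not linearly reductive.
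The case $I=\emptyset$ says that the top derivative of the $\sbar$-part of the space of automorphic functions is
free of rank one over the derived ring of functions on $\Loc_\sbar$ (Corollary~\ref{cor:main}).
This is the global counterpart of the theorems of~\cite{H} and~\cite{HM}. We do not
determine the lower derivatives, so Zhu's conjecture at an arbitrary compact open level
is not settled here.

The closest earlier results have coefficients of characteristic zero. The cuspidal
part of the cohomology of Drinfeld's shtukas was found by L.~Lafforgue~\cite{LL}.
V.~Lafforgue and Zhu~\cite{VL,LZ} spread the cohomology of shtukas out over the space of
parameters and described it at the elliptic ones. When $S$ is empty and the coefficients
are $\overline\QQ_\ell$, the whole cohomology is known, under conditions on $p$, from the trace
formula of~\cite{AGKRRV2} and the geometric Langlands equivalence in characteristic
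$p$~\cite{GR,O}. That equivalence rests on a lift to characteristic zero and on
$D$-modules, which reach neither torsion coefficients nor wild ramification.

We take two ideas from~\cite{AGKRRV1,AGKRRV2}: the cohomology of shtukas is the trace of a
kernel, and Xue's smoothness theorem allows Beilinson's spectral projector to be inserted
into this trace. Section~\ref{sec:projector} establishes the second point for an open curve
and torsion coefficients, by retracting onto the case of a free group treated in~\cite{FS}.
The rest of the paper shows that at Whittaker level the projector is a kernel of rank one,
so that its trace can be read off. The starting point is that the top derivative is an
eigenspace for a \emph{compact} subgroup of the mirabolic group (Lemma~\ref{lem:level}).
With this level structure the Fourier expansion of an automorphic sheaf has no degenerate
terms. We deduce in section~\ref{sec:whittaker} that the Poincar\'e sheaf is a generator.
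In section~\ref{sec:laumon} we compute the first coefficient of its projection, using the
construction of Drinfeld and Laumon~\cite{La1} (see~\cite{He} for parabolic level
and~\cite{G} for modular coefficients). The descent in that construction is obtained from
Lafforgue's theorem, an idea found in the appendix of~\cite{FGV}, after lifting to
characteristic zero by the method of de Jong and Drinfeld~\cite{dJ,Dr}.

\section{Shtukas and their top derivative}\label{sec:shtukas}

Let $X$ be a smooth, projective, geometrically connected curve over a finite field $\FF_q$ of
characteristic $p$, with function field $K$. Let $S$ be a nonempty finite set of places,
regarded also as a reduced divisor, and put $U=X\setminus S$. Let $\ell\neq p$ be an odd prime,
$k=\overline\FF_\ell$, and $\Lambda$ the quotient of $W(k)$ by a power of $\ell$. We fix a
square root of $q$ and a nontrivial character $\psi$ of $\FF_q$, both over $W(k)$. Except when we
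count points, schemes and stacks are base changed to $\overline\FF_q$. Fix a closed point
$x_0$ of $U$. We write $\Gamma$ for the geometric fundamental group of $U$ at $x_0$, and
$\Weil(U)$ for the Weil group.

For an Artin stack $Y$ locally of finite type, $\Shv(Y)$ is the unbounded derived
$\infty$-category of \'etale sheaves of $\Lambda$-modules, with the six operations
of~\cite{LiZ}. For smooth $Z$ we denote by $Z_\sharp$ the left adjoint of pullback along a
projection with fiber $Z$; it is $!$-pushforward shifted by $2\dim Z$. For a discrete or
profinite group $\Pi$, we let $\Shv(\Pi)$ be the derived category of discrete
$\Lambda[\Pi]$-modules.

Put $G=\GL_n$, and let $\hG$ be $\GL_n$ over $\Lambda$, with standard representation $\St$. Let $\Rep$
be the ind-completion of the category of perfect complexes on $B\hG$. It contains the bounded below
derived category of all representations as a full subcategory, and $\Rep^{\otimes I}$ is the
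same category for $\hG^I$. We normalize the Satake equivalence~\cite{MV} so that polynomial
representations correspond to modifications $E'\subset E$ of a given bundle $E'$, and so that Satake
sheaves are perverse relative to the legs. For a representation $V$ of $\hG^I$ on a finite free module,
$H^j_c(\Sht_{I,V})$ denotes the compactly supported cohomology of the Satake sheaf of $V$ on the stack
of shtukas with all legs at $x_0$, in the limit over all level structures supported on $S$. It is a smooth
representation of $\prod_{v\in S}G(K_v)$.

Set $L_i=\Omega_X(S)^{\otimes(n-i)}$ and $E_0=L_1\oplus\dots\oplus L_n$, and identify $G(K_v)$ and $G(\OO_v)$
with the automorphism groups of $E_0$ over $K_v$ and $\OO_v$. Let $N$ be the upper unipotent subgroup, and $\Mir$ the subgroup
of matrices with the same first column as the identity. The entries $u_{i,i+1}$ of an element of
$N(K_v)$ are differentials, and we put
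$$\Psi(u)=\psi\Big(\sum_i\tr\operatorname{res}u_{i,i+1}\Big).$$
We also write $\Psi$ for the corresponding Artin--Schreier sheaves. The superscript $(n)$ denotes
$(N,\Psi)$-coinvariants at all places of $S$.

For $v\in S$ the character $\Psi$ of $N(\OO_v)$ factors through the residue field, and so extends to the
pro-$p$ Iwahori subgroup. Given a divisor $D\geq S$ supported on $S$, let $\cJ_D$ consist of the
elements of the product of these subgroups whose first column is that of the identity modulo $D$.
Let $\cJ=\prod_{v\in S}\cJ_v$ be the intersection of the $\cJ_D$.

\begin{lemma}\label{lem:level}
Let $v\in S$.
\begin{enumerate}
\item For every smooth $W(k)[\Mir(K_v)]$-module $M$, the $\Psi$-eigenspace of $\cJ_v$ maps
isomorphically onto $M^{(n)}$.
\item An irreducible generic complex representation of $G(K_v)$ has a nonzero $\Psi$-eigenvector for the
factor of $\cJ_D$ at $v$, provided its conductor is at most the multiplicity of $v$ in $D$.
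\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be the unipotent radical of $\Mir(K_v)$. As in~\cite{BZ}, $M$ is the space of compactly supported
sections of an equivariant sheaf on the character group of $A$. The $\Psi$-eigenspace of $A\cap\cJ_v$
consists of the sections over the compact open set of characters that agree with $\Psi$ on $A\cap\cJ_v$. The
pro-$p$ Iwahori subgroup of $\GL_{n-1}$ is transitive on this set, and the stabilizer of $\Psi|_A$ is the
group $\cJ_v$ for $\GL_{n-1}$. So the eigenspace in (1) is the analogous eigenspace in the coinvariants $M_{A,\Psi}$,
and (1) follows by induction on $n$.

For (2), translate the essential vector of~\cite{JPS} by the diagonal matrix that accounts for the conductor
of $\Psi$. The result is fixed by the lower triangular part of $\cJ_D$, and the Whittaker functional does not vanish
on it. Average it over $N(\OO_v)$ against $\Psi^{-1}$. This does not change the value of the functional,
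and by the Iwahori factorization it gives an eigenvector.
\end{proof}

Thus $H^j_c(\Sht_{I,V})^{(n)}$ is the union over $D$ of the $(\cJ_D,\Psi)$-eigenspaces. We fix $D$ and describe
such an eigenspace as a trace. Let $\Bun=\Bun_D$ classify rank $n$ bundles $E$ with a \emph{framing} $E_0|_S\cong E|_S$
and a map $L_1|_D\to E|_D$ compatible with the framing. The unipotent group $N_S=N(\OO_S)$ acts on framings.
Let $\cC(Z)$ be the full subcategory of $(N_S,\Psi)$-equivariant objects in $\Shv(\Bun\times Z)$. Let
$\cK(Z)$ be the monoidal category of kernels on $\Bun\times\Bun\times Z$ that are equivariant against
$\Psi$ in one variable and $\Psi^{-1}$ in the other. It acts on $\cC(Z)$ by $*$-pullback, tensor product and
$!$-pushforward, and its unit is the kernel of averaging over $N_S$. We omit $Z$ when it is a point.

The Satake equivalence gives monoidal functors $V\mapsto T_V$ from $\Rep^{\otimes I}$ to $\cK(U^I)$,
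natural in $I$. Let $\Phi$ be the kernel of pullback by the Frobenius of $\Bun$. Let
$\tr:\cK(Z)\to\Shv(Z)$ be restriction to the diagonal followed by $!$-pushforward, and put
$$H_I(V)=\tr(\Phi T_V)\in\Shv(U^I).$$
By base change, and Lang's theorem for $N_S$, this is the $(\cJ_D,\Psi)$-eigenspace in the cohomology of shtukas.
(Whether $\Psi$ or its inverse appears is a matter of convention; the two are conjugate.) The partial Frobenius morphism at $i\in I$
is the isomorphism that carries the $i$th factor of $T_V$ past $\Phi$ and around the trace.

\begin{theorem}[Xue]\label{thm:xue}
For $V$ of finite rank, the complex $H_I(V)$ is bounded and its cohomology sheaves are ind-lisse. Monodromy and
the partial Frobenius morphisms act on their stalks through $\Weil(U)^I$. These stalks are finitely generated over the
spherical Hecke algebra at any place of $U$, whose action commutes with $\Weil(U)^I$ and with fusion.
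\end{theorem}

Finite generation is proved with integral coefficients in~\cite{X1}, section 5. The rest is the smoothness theorem
of~\cite{X2}; for integral coefficients see also~\cite{X1}, sections 7 and 8, and~\cite{EX}. The statements over $\Lambda$
follow by reduction and extension of scalars. Xue divides by a central lattice, which is harmless, since our stacks
are disjoint unions of copies of hers. In particular $\Gamma^I$ acts on each of these stalks through a finite quotient.

\section{The stack of parameters}\label{sec:parameters}

For a free group $F$, let $B_F$ be the ring of functions on $\Hom(F,\hG)$ and $\fZ_F$ its subring of invariants.
By~\cite{Do}, $B_F$ has a good filtration, and $\fZ_F$ is generated by the coefficients of the characteristic polynomials
of the elements of $F$. The geometric points of $\Spec\fZ_F$ are the semisimple representations of $F$. We shall
reduce questions about $\Gamma$ to free groups by means of the following lemma.

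\begin{lemma}\label{lem:retract}
Let $\Gamma_0$ be an open normal subgroup of $\Gamma$, and let $\Delta$ be the quotient of $\Gamma$ by the kernel
of the map from $\Gamma_0$ to its maximal pro-$\ell$ quotient.
\begin{enumerate}
\item The functors $\Shv(\Delta^I)\to\Shv(U^I)$ are fully faithful.
\item Some finite subset of $\Gamma$ generates $\Delta$ topologically. Let $F$ be the free group on it, and $\hF$ the completion of $F$ for
the normal subgroups of $\ell$-power index in the preimage of $\Gamma_0$. Then $\hF\to\Delta$ has a continuous
splitting, and the functors $\Shv(\hF^I)\to\Shv(F^I)$ are fully faithful.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $U$ is an affine curve, it has the same cohomology as $\Gamma$, and $\Gamma$ has $\ell$-cohomological dimension at
most one. The same bound holds for the kernel of $\Gamma\to\Delta$, which has no quotient of order $\ell$ and is therefore acyclic.
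Hence $\Delta$ and $U$ have the same cohomology with coefficients in any finite $\Delta$-module of $\ell$-power order. By the K\"unneth formula so do their powers.
These cohomology theories have finite cohomological dimension and commute with colimits, so (1) follows.

The group $\Delta$ is finitely generated because $H^1(\Gamma_0,\FF_\ell)$ is finite. The argument just given, applied to the
profinite completion of $F$, compares $\hF$ with $F$. Finally, the kernel of $\hF\to\Delta$ is pro-$\ell$ and $\Delta$ has
$\ell$-cohomological dimension at most one, so the extension splits.
\end{proof}

Let $\sbar:\Gamma\to\GL_n(k)$ be continuous and semisimple, and take $\Gamma_0$ inside its kernel. For $\Pi$ one of
$\Gamma$, $\Delta$, $\hF$, $F$, a \emph{family of type $\sbar$} is a finitely generated $\Lambda$-algebra $R$ with an action of
$\hG$, together with a continuous equivariant homomorphism $\sigma:\Pi\to\hG(R)$ whose geometric fibers all have semisimplification $\sbar$.
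In such a family the preimage of $\Gamma_0$ acts through a finite $\ell$-group, because its augmentation ideal acts
nilpotently. So families on $\Gamma$ and on $\Delta$ are the same thing, as are families on $F$ and on $\hF$.

Let $\fm\subset\fZ_F$ be the maximal ideal of $\sbar$. Every family on $F$ is pulled back from $B_F/\fm^\nu B_F$ for
large $\nu$. Every family on $\Gamma$ is pulled back from the largest quotient $R_\nu$ of this ring over which the kernel of $\hF\to\Delta$ acts
trivially. We write $\sigma_\nu$ for the family over $R_\nu$.

The derived stack $\Loc$ classifies rank $n$ local systems $\sigma$ on the geometric curve $U$, over truncated animated $\Lambda$-algebras,
together with an isomorphism $\sigma\cong\Frob^*\sigma$. It is the disjoint union of the substacks $\Loc_\sbar$ on which
$\sigma$ has type $\sbar$, and $\Loc_\sbar$ is empty unless $\sbar\cong\Frob^*\sbar$. By Lemma~\ref{lem:retract} and
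induction on the Postnikov tower, the comparisons of $\Gamma$ with $\Delta$, and of $F$ with $\hF$, persist over animated rings. The derived space of local systems
of type $\sbar$, trivialized at $x_0$, is thus a retract of the completion of $\Hom(F,\hG)$ along $\fm$. It is therefore the classical
ind-scheme $\colim\Spec R_\nu$, and
\begin{equation}\label{eq:loc}
R\Gamma(\Loc_\sbar,V)=\lim_\nu R\Gamma\big(\hG,\,V\otimes\OO(\sigma_\nu,\Frob^*\sigma_\nu)\big),
\end{equation}
where $\OO(\sigma,\tau)$ is the ring of functions on the derived scheme of isomorphisms between two local systems.

\begin{definition}
Let $\Pi$ be a group or the curve $U$. A \emph{system} on $\Pi$ is a collection of $\Lambda$-linear, colimit preserving functors
$\Rep^{\otimes I}\to\Shv(\Pi^I)$, natural in the finite set $I$.
\end{definition}

The functors $H_I$ form a system $H$ on $U$. Systems can be pulled back along homomorphisms, and one can equally consider systems
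with coefficients in any presentable $\Lambda$-linear category $\mathcal D$.

\begin{lemma}[cf.~\cite{FS}, section X.3]\label{lem:free}
Systems on a free group $F$ with coefficients in $\mathcal D$ are equivalent to $\Lambda$-linear colimit preserving functors
$\mathsf h:\Mod_{B_F}(\Rep)\to\mathcal D$. The system attached to $\mathsf h$ is $V\mapsto\mathsf h(V\otimes B_F)$.
\end{lemma}
\begin{proof}
A system is a functor out of the colimit of $\Rep^{\otimes I}$ over all maps from finite sets $I$ to $BF$. This colimit is the tensor of the
commutative algebra $\Rep$ with the space $BF$. By rigidity $\Rep$ is the category of $\OO(\hG)$-modules in $\Rep\otimes\Rep$, so
its tensor with a circle is $\Mod_{\OO(\hG)}(\Rep)$. Now write $BF$ as a wedge of circles.
\end{proof}

\begin{proposition}\label{prop:decompose}
There is a decomposition of systems $H=\bigoplus H_\sbar$, over the semisimple $\sbar$ with $\sbar\cong\Frob^*\sbar$. For $V$ of finite
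rank, the cohomology of $H_\sbar(V)$ is stable under $\Weil(U)^I$ and is killed by a power of the maximal ideal of $\sbar$.
The system $H_\sbar$ comes from $\Delta$ whenever $\Gamma_0\subset\ker\sbar$.
\end{proposition}
\begin{proof}
Let $\fZ$ be the ring $\fZ_F$ for the free group on the whole set $\Gamma$. By inserting further legs at $x_0$, we obtain from $H$ a system on this
free group with coefficients in the category of systems on $U$. Lemma~\ref{lem:free} then makes $H$ a $\fZ$-module.

The $i$th coefficient of the characteristic polynomial of $\gamma$ acts on $H^j(V)$ by creating two legs labeled by $\bigwedge^i\St$ and its dual, applying $\gamma$ to the first, and
annihilating them. By Theorem~\ref{thm:xue}, this depends only on the image of $\gamma$ in a finite quotient of $\Gamma$. So the image of $\fZ$
in $\End H^j(V)$ is a finitely generated $\Lambda$-algebra whose geometric points are semisimple representations of a finite group. It is
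therefore Artinian. Hence $H$ is the direct sum of its localizations $H_\sbar$ at the maximal ideals of continuous representations $\sbar$, and each
$H^j_\sbar(V)$ is killed by a power of the corresponding ideal. Because the action of $\Gamma^I$ extends to $\Weil(U)^I$ compatibly with fusion,
the operators above commute with $\Weil(U)^I$, and are unchanged when $\gamma$ is conjugated by $\Weil(U)$. So only Frobenius invariant $\sbar$ occur.

By the Cayley--Hamilton theorem, an element of $\ker\sbar$ acts unipotently on each leg of $H^j_\sbar(V)$, and so with $\ell$-power order. Thus $\Gamma^I$ acts
through $\Delta^I$, and the last assertion follows from Lemma~\ref{lem:retract}.
\end{proof}

\section{The spectral projector}\label{sec:projector}

For a smooth scheme $Z$, put
$$\Ran(Z)=\colim_{I\to J}\ \Rep^{\otimes I}\otimes\Shv(U^J\times Z).$$
The index category is that of twisted arrows of finite sets. The transition functors are tensor product in $I$ and $!$-pushforward in $J$.
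This is the construction of~\cite{AGKRRV1}, section 11, of which we need only the following formal properties. Disjoint union makes
$\Ran(Z)$ symmetric monoidal. Pullback in $Z$ and the functors $Z_\sharp$ are defined term by term, and satisfy base change and the projection formula. The
diagonal of $U$ gives a symmetric monoidal functor $t:\Rep\to\Ran(U)$. Finally, the kernels $T_V$ assemble into monoidal functors
$\Ran(Z)\to\cK(Z)$, which are compatible with these operations and take $t(V)$ to $T_V$. We use the same letter for an object and its kernel.

Pullback of commutative algebras from $\Ran$ to $\Ran(U)$ has a left adjoint, given by
\begin{equation}\label{eq:integral}
\int_UA=\colim_{\phi:I\to J}\ U^J_\sharp\Big(\bigotimes_{i\in I}\operatorname{pr}_{\phi(i)}^*A\Big).
\end{equation}
Indeed, the right side maps to the left, both commute with sifted colimits, and both send the free algebra on $M$ to the free algebra
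on $U_\sharp M$. The same formula defines $\int_\Pi$ for $\Pi=\Delta$, $\hF$ or $F$, with $\Pi^J_\sharp$ the left adjoint of inflation.
Lemma~\ref{lem:retract} shows that these adjoints exist, that $\int_\Delta$ agrees with $\int_U$, and that $\int_{\hF}$ agrees with $\int_F$. The last of these is the colimit of a diagram of algebras indexed by $BF$.

Let $(R,\sigma)$ be a family on $\Gamma$. A subscript $R$ on a category means its tensor product with $\Mod_R(\Rep)$. Then $\sigma$ is a symmetric
monoidal functor $V\mapsto V_\sigma$ from $\Rep$ to $\Shv(U)_R$. Given two symmetric monoidal functors $\sigma,\tau$ from $\Rep$ to the same category, let $A(\sigma,\tau)$ be the image of
$\OO(\hG)\in\Rep\otimes\Rep$. It is the universal commutative algebra over which $\sigma$ and $\tau$ are identified. Beilinson's \emph{projector} is the commutative algebra
$$P_\sigma=\int_UA(t,\sigma)\in\Ran_R.$$

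Colimits in $\Rep$ need not agree with those in the usual derived category, so we note one case in which they do. Because $\hG$ is open in $\Mat_n$, its diagonal has a finite equivariant
Koszul resolution. For finitely generated $F$, it follows that $\int_FA(\sigma,\tau)$ is the Koszul complex of the equations $g\sigma(\gamma)=\tau(\gamma)g$, with $g\in\hG$ and $\gamma$ in a basis of $F$.

\begin{lemma}\label{lem:eigen}
Let $\sigma$ and $\tau$ be families over $R$. There are isomorphisms of $P_\sigma$-modules
$$T_VP_\sigma\cong V_\sigma\otimes P_\sigma,\qquad P_\sigma P_\tau\cong\OO(\sigma,\tau)\otimes P_\sigma.$$
The two descriptions of $T_VP_\sigma P_\tau$, by means of $\sigma$ and of $\tau$, differ by the tautological isomorphism of $V_\sigma$ with $V_\tau$ over $\OO(\sigma,\tau)$.
\end{lemma}
\begin{proof}
By construction $t$ and $\sigma$ are identified over $P_\sigma$. This gives the first isomorphism. Since $\int_U$ commutes with extension of scalars, it also gives the
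other assertions, with $\int_UA(\sigma,\tau)$ in place of $\OO(\sigma,\tau)$. This algebra is a retract of $\int_FA(\sigma,\tau)$, so it is a bounded complex of representations.
By its universal property it is then $\OO(\sigma,\tau)$.
\end{proof}

\begin{proposition}\label{prop:spectral}
For $V$ of finite rank, the units of the algebras $P_{\sigma_\nu}$ induce an isomorphism on stalks at $x_0$
$$H_\sbar(V)\ \cong\ \lim_\nu R\Gamma\big(\hG,\tr(\Phi T_VP_{\sigma_\nu})\big).$$
\end{proposition}
\begin{proof}
Given a system $H'$ and a family $\sigma$ on $\Pi$, define $H'\langle\sigma\rangle(V)$ as follows. Take the terms of~\eqref{eq:integral} for $A(t,\sigma)$, add a leg labeled by $V$ at the base point, and apply $H'$ before forming $\Pi^J_\sharp$ and the
colimit. For the system $H$ on $U$ the result is the stalk of $\tr(\Phi T_VP_\sigma)$. A homomorphism $f:\Pi'\to\Pi$ induces
maps $(f^*H')\langle\sigma f\rangle\to H'\langle\sigma\rangle$. These are compatible with composition, and with the maps from $H'$ given by the term $I=J=\emptyset$.

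Let $H'=H_{\overline\tau}$ be one of the summands in Proposition~\ref{prop:decompose}. We must show that $H'\langle\sigma_\nu\rangle=0$ if $\overline\tau\not\cong\sbar$, and that if $\overline\tau=\sbar$ the map
\begin{equation}\label{eq:completion}
H'(V)\longrightarrow\lim_{(R,\sigma)}R\Gamma\big(\hG,H'\langle\sigma\rangle(V)\big)
\end{equation}
is an isomorphism. Here the limit is over all families of type $\sbar$. Take $\Gamma_0=\ker\sbar\cap\ker\overline\tau$. By Lemma~\ref{lem:retract} we may replace $U$ by $\Delta$. The objects and the map
in question are then retracts of their analogues for $\hF$, which agree with those for $F$.

On $F$ the system is given by a functor $\mathsf h$, as in Lemma~\ref{lem:free}. So $H'\langle\sigma\rangle(V)$ is obtained by applying $\mathsf h$ to $V\otimes\int_FA(\sigma^{\rm univ},\sigma)$,
where $\sigma^{\rm univ}$ is the representation over $B_F$. The equations that define this integral form a regular sequence and determine $\sigma^{\rm univ}$, so the integral is $\OO(\hG)\otimes R$.
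If $\overline\tau\not\cong\sbar$, choose an element of $\fm$ that does not vanish at $\overline\tau$. It is nilpotent on $R$ and invertible on $\mathsf h$, so $H'\langle\sigma\rangle=0$.

If $\overline\tau=\sbar$, the target of~\eqref{eq:completion} is $\lim\mathsf h(V\otimes B_F/\fm^\nu B_F)$. As $B_F$ is Noetherian, the tower $B_F/\fm^\nu B_F$ is pro-isomorphic to the tower of Koszul complexes on the powers of a set of generators of $\fm$.
Thus the target is the derived $\fm$-adic completion of $H'(V)$. But $H'(V)$ is already complete, since its cohomology is killed by a power of $\fm$.
\end{proof}

\section{Whittaker coefficients}\label{sec:whittaker}

Let $\lambda=(\lambda_1,\dots,\lambda_n)$ be a sequence of effective divisors on $U$. Let $\cN_\lambda$ classify bundles $E$ with a full flag of subbundles $E_i$, isomorphisms $E_i/E_{i-1}\cong L_i(\lambda_i)$, and a
compatible framing. The map $L_1\to E$ defines a morphism $f_\lambda:\cN_\lambda\to\Bun$. The extension $E_{i+1}/E_{i-1}$ is split along $S$, so it has a class in $H^1(X,\Omega_X(\lambda_i-\lambda_{i+1}))$.
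If $\lambda_1\leq\dots\leq\lambda_n$ we can add these classes in $H^1(X,\Omega_X)$, which gives an Artin--Schreier sheaf $\Psi$ on $\cN_\lambda$. The \emph{Poincar\'e sheaf} is
$$\cP=f_{0!}\Psi\in\cC,$$
and the \emph{first coefficient} $c:\cC(Z)\to\Shv(Z)$ is the right adjoint of $\cG\mapsto\cP\boxtimes\cG$. It is computed by $f_0^!$, a twist, and $*$-pushforward along $\cN_0$, which is the quotient of an affine space by a
unipotent group. Hence it commutes with colimits and with smooth base change in $Z$, and $c(\cF\boxtimes\cG)=c(\cF)\otimes\cG$.

We need a modular form of the geometric Casselman--Shalika formula; the paving used in its proof is that of~\cite{NP}. Let $y$ be a point of $U$, with uniformizer $\varpi$. For $\mu\in\ZZ^n$, let
$L^\mu$ be the lattice $\bigoplus\varpi^{-\mu_i}L_i$ at $y$. Let $\Wh_\mu(V)$ be the compactly supported cohomology of $N(K_y)/N(\OO_y)$ with coefficients in the tensor product of $\Psi^{\pm1}$ with the Satake sheaf of $V$,
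evaluated on the pair $(uL^0,L^\mu)$.

\begin{lemma}\label{lem:CS}
Suppose $V$ has a Weyl filtration. Then $\Wh_\mu(V)=0$ unless $\mu$ is nondecreasing and the Weyl module of highest weight $(\mu_n,\dots,\mu_1)$ occurs in the filtration.
\end{lemma}
\begin{proof}
We may assume $\Lambda=k$. The stabilizer of $L^\mu$ in $N(K_y)$ preserves the Satake sheaf, and $\Psi$ is trivial on it only when $\mu$ is nondecreasing. So $\Wh_\mu=0$ for all other $\mu$.

Suppose $\mu$ is nondecreasing, and put $|\mu|=\sum_{a<b}(\mu_b-\mu_a)$. The dimension estimate for semi-infinite orbits (\cite{MV}, Theorem 3.2) places $\Wh_\mu(V)$ in degrees $\leq-|\mu|$. The lattices of colength $i$ in
$L^\mu$ that contain $\varpi L^\mu$ form a Grassmannian. Its Schubert cells are the orbits, under the stabilizer, of the lattices $L^{\mu-\epsilon}$, where $\epsilon\in\{0,1\}^n$ has sum $i$. So $\Wh_\mu(V\otimes\bigwedge^i\St)$ is filtered by the complexes
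$\Wh_{\mu-\epsilon}(V)[\,|\epsilon|\,]$. By induction, $\Wh_\mu$ of a tilting module lies in degree $-|\mu|$. A module with a Weyl filtration has a finite right resolution by tilting modules, so $\Wh_\mu(V)$ lies in degrees $\geq-|\mu|$, and hence in
that degree alone. Its dimension is therefore an Euler characteristic. By the filtration above and Pieri's rule, it is the multiplicity of the Weyl module.
\end{proof}

\begin{proposition}\label{prop:generator}
Let $\cF$ be an object of $\cC(Z)$ such that $c(T_V\cF)$ vanishes on $U^I\times Z$ for all $I$ and $V$. Then $\cF=0$.
\end{proposition}
\begin{proof}
Suppose $\cF\neq0$. We first find a variety $B$, and a family $\lambda$ of nondecreasing sequences over $B$, such that the $*$-pushforward of $f_\lambda^!\cF\otimes\Psi^{-1}$ to $B\times Z$ is nonzero. We use repeatedly that
$!$-pullback along a surjection of finite type is conservative.

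Given a divisor $\lambda_j$ over $B$, let $\cE_j$ classify bundles framed by $\bigoplus_{i\geq j}L_i$, with a compatible subbundle $L_j(\lambda_j)$. We construct nonzero complexes $\cF_j$ on $\cE_j\times Z$, equivariant for rows $j,\dots,n$ of $N_S$.
After twisting $\cF$ by a power of $T_{\det}$ at $x_0$, we may assume it is nonzero on the open set where $H^1(X,E\otimes L_1^{-1}(-D))=0$. There the map $L_1|_D\to E|_D$ extends to $X$. The extension vanishes along a divisor contained in $U$.
So for some symmetric power $B$ of $U$, the $!$-pullback $\cF_1$ of $\cF$ to $\cE_1\times Z$ is nonzero.

Over the stack of framed quotient bundles $M$, the stack $\cE_j$ is the vector bundle stack of extensions of $M$ by $L_j(\lambda_j-S)$. By Serre duality its dual is the space of maps $L_{j+1}(\lambda_j)\to M$. The Fourier transform of $\cF_j$, formed
with $!$-pullback and $*$-pushforward, is nonzero. Equivariance for the $j$th row of $N_S$ says that it is supported on the maps compatible with the framing. Such a map is nonzero, and vanishes along a divisor in $U$.
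Multiply $B$ by a symmetric power of $U$, and let $\lambda_{j+1}-\lambda_j$ be this divisor. For a suitable degree, the $!$-pullback $\cF_{j+1}$ of the transform to $\cE_{j+1}\times Z$ is nonzero.
Finally $\cE_n=B$, and by base change $\cF_n$ is, up to shift, the pushforward we wanted.

After a further pullback we may take $B$ to be the space of distinct points $y_1,\dots,y_r$ of $U$, with $\lambda$ supported on these points and of constant multiplicities. Let $V$ be the external product of the Weyl modules with these multiplicities as highest weights.
Over $B$, the complex $T_V\cP$ is pushed forward from the stack of modifications $E'\subset E$ with $E'\in\cN_0$. Saturating the flag of $E'$ in $E$ stratifies this stack, with strata lying over the various $\cN_\mu$. By the residue theorem,
the cohomology of a fiber over $\cN_\mu$ is a product of complexes $\Wh$, one for each $y_a$. By Lemma~\ref{lem:CS} only $\mu=\lambda$ contributes. In that case the support in each fiber is the single point $u=1$.
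So $T_V\cP\cong f_{\lambda!}\Psi$ over $B$, up to shift. By adjunction, $\cF_n$ is a shift of the restriction of $c(T_{V^\vee}\cF)$ to $B\times Z$. This is a contradiction.
\end{proof}

The proposition also holds in $\cC(Z)_R$, as one sees by testing against the compact objects of $\Mod_R(\Rep)$.

\section{Laumon sheaves in families}\label{sec:laumon}

In this section $\sbar$ is Frobenius invariant, and $(R,\sigma)$ is one of the families $(R_\nu,\sigma_\nu)$. We shall compute $c(P_\sigma\cP)$ by approximating $P_\sigma$ with constructible kernels.

Call an object of $\Shv(Y)_R$ \emph{constructible} if it is compact on every affine chart of $Y$. This is an \'etale local condition, since the charts have finite cohomological dimension. Compact objects are generated by external products, so constructibility is preserved
by the operations attached to representable maps of finite type, and by $c$. These operations also commute with specialization from $R$ to $k$. The stalks of a constructible object are equivariant perfect complexes on $\Spec R$, and $\sbar$ lies in the closure of every orbit.
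Therefore \emph{a constructible object vanishes if its specialization at $\sbar$ does.}

Replacing $\OO(\hG)$ by $\OO(\Mat_n)$ in the definition of $A(t,\sigma)$ gives a graded algebra $A^+$, with $A^+_d=\Sym^d(\St\otimes\sigma^\vee)$. Let $\delta$ be the invertible object $t(\det)\otimes\det\sigma^{-1}$, and $\delta_x$ its fiber at a point $x$ of $U$.
The determinant is a map $\delta\to A^+_n$, and $A(t,\sigma)$ is obtained from $A^+$ by inverting it. Put
$$P^+=\int_UA^+=\bigoplus_{d\geq0}P^d.$$
The augmentation ideal of $P^+$ is given by the analogue of~\eqref{eq:integral} for nonunital algebras, in which all sets are nonempty and all maps are surjective; the proof is the same. So for $d>0$, the object $P^d$ is a colimit of terms
$U^J_\sharp\bigotimes_iA^+_{d_i}$ with $d_i>0$ and $\sum d_i=d$. Each term comes with a finite map from $U^J$ to the symmetric power $U^{(d)}$.

Let $\cY^d$ classify inclusions $E'\subset E$, with $E'\in\cN_0$ and $E/E'$ of length $d$ and supported on $U$. It maps to $U^{(d)}$. Each of the terms above gives a Satake sheaf on $\cY^d\times_{U^{(d)}}U^J$. Shift these by $2|J|$, push them forward
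to $\cY^d$, and let $\cL^d_\sigma$ be their colimit. For $d=0$ take the constant sheaf. Let $\Bun'$ classify framed bundles $E$ with a map $s:L_1\to E$ compatible with the framing. There are maps
$$\cY^d\xrightarrow{\ \eta\ }\Bun'\xrightarrow{\ \beta\ }\Bun,$$
and we set $\Aut^d_\sigma=\eta_!(\cL^d_\sigma\otimes\Psi)$. Then $P^d\cP=\beta_!\Aut^d_\sigma$. The map $\beta$ is an affine bundle over the open substack $\Bun^+$ on which $H^1(X,E\otimes L_1^{-1}(-D))=0$.
These definitions commute with specialization, and make sense for any local system over a finite ring of $\ell$-power order.

\begin{lemma}\label{lem:laumon}
\begin{enumerate}
\item Map the space of distinct points $y_1,\dots,y_r$ to $U^{(d)}$ by $\sum m_ay_a$. The $!$-pullback of $\cL^d_\sigma$ along this map is the Satake sheaf of $\boxtimes_aA^+_{m_a}$, shifted by $2r$. In particular $\cL^d_\sigma$ is constructible.
\item Up to shift, $\cL^d_\sbar$ is the intermediate extension of its restriction over the reduced divisors, where it is the symmetrized external power of $\sbar^\vee$.
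\end{enumerate}
\end{lemma}
\begin{proof}
After the base change in (1), each $U^J$ becomes, up to nilpotents, a disjoint union of copies of the base, indexed by surjections from $J$ to $\{1,\dots,r\}$. We obtain a colimit over the twisted arrows $I\to J$ in the category of finite sets surjecting onto $\{1,\dots,r\}$.
Its terms depend only on $I$, and the projection from twisted arrows to their sources is cofinal. So the colimit is the value at the final object $I=\{1,\dots,r\}$, which proves (1).

For (2), measure perversity relative to $\cN_0$. By (1), the $!$-restriction of $\cL^d_\sbar[-d]$ over a stratum of dimension $r$ lies in perverse degree $d-r$. It remains to bound the $*$-restriction, and it suffices to show that the $*$-fibers of $\cL^d_\sbar$ over $U^{(d)}$ lie in perverse
degree $-2d$. These fibers are constructible for the orbit stratification of a product of affine Grassmannians. Their perverse degrees are therefore detected by the sum of the weight functors of~\cite{MV}, which is defined by $*$-restriction and $!$-pushforward and so commutes with base change and colimits.

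Applying this functor to our colimit replaces $\St$ by the constant sheaf $k^n$. Over a strict henselization of $U^{(d)}$, the sheaf $\sbar$ is trivial on the universal divisor. We are left with the same colimit, formed on $U^{(d)}$, for a polynomial ring in $n^2$ variables.
A tensor product of monomials defines a map from $U^J$ to a product of $n^2$ symmetric powers of $U$, of total degree $d$. The trace maps then send the colimit to the sum of the direct images of the dualizing complexes of these products. This is an isomorphism, by the computation made for (1).
The products are smooth of dimension $d$ and finite over $U^{(d)}$, so the stalks lie in degree $-2d$.
\end{proof}

The map from $\cY^d$ to the stack $\Coh^d$ of torsion sheaves of length $d$ on $U$ is smooth. So (2) says that $\cL^d_\sbar$ is a shift of the pullback of Laumon's perverse sheaf on $\Coh^d$.

\begin{lemma}\label{lem:fourier}
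The complex $\Aut^d_\sbar$ is perverse up to shift, and its natural map to $\eta_*(\cL^d_\sbar\otimes\Psi)$ is an isomorphism. Moreover, $\RHom(\Aut^0_\sbar,\Aut^0_\sbar)=k$.
\end{lemma}
\begin{proof}
Let $\cM_j$ classify coherent sheaves $M$ on $X$ of degree $d+\sum_{i\geq j}\deg L_i$ that are locally free near $S$ and framed by $\bigoplus_{i\geq j}L_i$. Let $\cM'_j$ classify such sheaves together with a map $L_j\to M$ compatible with the framing. Any such map is injective.
The relevant component of $\Bun'$ is open in $\cM'_1$, and $M\mapsto M/L_n$ is a smooth map from $\cM'_n$ to $\Coh^d$.

For $j<n$, the stack $\cM'_j$ is the vector bundle stack over $\cM_{j+1}$ of extensions of $M$ by $L_j(-S)=L_{j+1}\otimes\Omega_X$. Locally represent $\RHom(L_{j+1},M)$ by a map of vector bundles $Q^0\to Q^1$.
Then $\cM'_j=[Q^{0\vee}/Q^{1\vee}]$, while $\cM'_{j+1}$ is a \emph{closed} substack of the kernel of $Q^0\to Q^1$. The Fourier transform therefore gives a fully faithful functor from sheaves on $\cM'_{j+1}$ to sheaves on $\cM'_j$.
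By~\cite{KL}, it is $t$-exact up to shift, and may be computed with either pushforward.

The composite of these correspondences classifies successive maps $L_1\to E$, $L_2\to E/L_1$, and so on. Over $\Bun'$ it is $\cY^d$, and the sum of the pairings is the function defining $\Psi$. Applying the composite functor to Laumon's sheaf gives the first two claims.
When $d=0$ the stack $\cM'_n$ is a point and the composite transform is extended by zero from $\Bun'$, which gives the third.
\end{proof}

For a point $x$ of $U$, let $i_x$ be the closed embedding $(E,s)\mapsto(E(x),s)$ of $\Bun'$ into itself. Trivialize the fiber of $\det\sbar$ at $x$. Multiplication by the determinant is then a map $i_{x*}\Aut^d_\sbar\to\Aut^{d+n}_\sbar$.

\begin{lemma}\label{lem:det}
The adjoint map $\Aut^d_\sbar\to i_x^!\Aut^{d+n}_\sbar$ is an isomorphism.
\end{lemma}
\begin{proof}
The multiplication comes from a map of complexes on $\cY^{d+n}$; let $\cG$ be its cone. By Lemma~\ref{lem:fourier}, the two pushforwards of $\cG\otimes\Psi$ along $\eta$ agree. By Verdier duality, it is thus enough to show that $\eta_!(\mathbb D\cG\otimes\Psi^{-1})$ has zero stalk at every $(E,s)$ with $s(x)=0$.

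By Lemma~\ref{lem:laumon}, each $!$-fiber of $\cG$ over $U^{(d+n)}$ is a product of Satake sheaves. The factor at $x$ corresponds to a graded piece of $\OO(\Mat_n)/(\det)$. This is the quotient of one module with a good filtration by another, so it has a good filtration. By Cauchy's formula, its highest weights all have last entry zero.
So in each $*$-fiber of $\mathbb D\cG$, the factor at $x$ has a Weyl filtration whose highest weights have last entry zero.

Map the fiber $\eta^{-1}(E,s)$ to an affine space by the Pl\"ucker coordinates $L_1\otimes\dots\otimes L_i\to\bigwedge^iE$ of the flag of $E'$. As in the proof of Proposition~\ref{prop:generator}, the cohomology of each fiber of this map is a product of complexes $\Wh_\mu$.
In the factor at $x$, the entry $\mu_1$ is the order of vanishing of $s$, which is positive. That factor is zero by Lemma~\ref{lem:CS}.
\end{proof}

The next lemma uses de Jong's conjecture, proved for odd $\ell$ by Gaitsgory~\cite{dJ,G}: a continuous representation of the arithmetic fundamental group of a smooth curve over $\FF_q$, on a finite dimensional vector space over a local field of characteristic $\ell$, has finite geometric image.

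\begin{lemma}\label{lem:descent}
If $D$ is sufficiently large in terms of $\sbar$, then for all $d$ the unit $\Aut^d_\sbar\to\beta^!\beta_!\Aut^d_\sbar$ is an isomorphism over $\Bun^+$.
\end{lemma}
\begin{proof}
We must show that $\Aut^d_\sbar$ is a pullback over $\Bun^+$. This is a geometric statement, so we may enlarge $\FF_q$ until each irreducible summand $\sbar_a$ of $\sbar$ is Frobenius invariant. We may also work over a finite field of coefficients.

We first lift $\sbar_a$, following~\cite{dJ,Dr}. Its deformation ring as a representation of $\Gamma$ is a power series ring, and the fixed locus of Frobenius is cut out by as many equations as there are variables. The special fiber of this locus is finite.
Otherwise there would be a Frobenius invariant deformation over a power series ring in one variable over a finite field, with nonconstant traces, contrary to de Jong's conjecture. So the fixed locus is finite and flat, and $\sbar_a$ lifts to an arithmetic local system over a ring $O$ of $\ell$-adic integers.

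Fix an isomorphism $\overline\QQ_\ell\cong\mathbb C$. Normalize the lifts to have determinants of finite order. Then twist them by unramified characters, whose values are $\ell$-adic units of absolute value one and whose ratios have infinite order. Let $\widetilde\sigma$ be the direct sum.
Its summands are irreducible and pairwise distinct over every finite extension of $\FF_q$. We take $D$ larger than its Artin conductor.

Work over any such extension. By~\cite{LL}, the summands correspond to distinct unitary cuspidal representations, tempered everywhere and compatible with the local correspondence. The representation $\pi$ induced from them is irreducible and generic.
The Eisenstein series embeds it in the space of automorphic forms: the series is holomorphic on the unitary axis, and its constant term is nonzero because the cuspidal factors are distinct. By Lemma~\ref{lem:level}, $\pi$ contains a nonzero $(\cJ_D,\Psi)$-eigenvector $\varphi$ that is spherical outside $S$.

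For $v\in S$, Lemma~\ref{lem:level} shows that $\varphi_v$ lies in the bottom step of the Bernstein--Zelevinsky filtration of $\pi_v$, since the quotient by this step has no top derivative. The degenerate terms in the mirabolic Fourier expansion of $\varphi$ factor through lower derivatives, which kill the bottom step.
Hence, for $g$ in $\prod_{v\in S}\Mir(K_v)\times G(\mathbb A^S)$,
\begin{equation}\label{eq:expansion}
\varphi(g)=\sum_{\gamma\in N(K)\backslash\Mir(K)}w(\gamma g),
\end{equation}
where $w=\prod w_v$ is the Whittaker function of $\varphi$. Such elements $g$ represent every rational point of $\Bun$, so $w\neq0$. For $v\in S$, Lemma~\ref{lem:level} also shows that the restriction of $w_v$ to $\Mir(K_v)$ is the eigenfunction supported on $N(K_v)\cJ_v$, which is unique up to a scalar.

The complexes $\cL^d$ for the finite quotients of $\widetilde\sigma$ form an $O$-adic complex with reduction $\cL^d_\sbar$. It inherits the estimates of Lemma~\ref{lem:laumon}, so it becomes Laumon's sheaf when $\ell$ is inverted.
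By~\cite{FGKV}, summing the trace function of this sheaf against $\Psi$, over all $E'$ that induce a given generic flag, gives the product of the unramified Whittaker functions, up to a constant depending on $d$.
(We normalize the Langlands correspondence to match.) So the trace function of $\Aut^d_{\widetilde\sigma}$ is a multiple of~\eqref{eq:expansion}, and is constant on the fibers of $\beta$.

Pass to an affine chart of $\Bun^+$, over which $\beta$ has a section $\epsilon$. The complexes $\Aut^d_{\widetilde\sigma}$ and $\beta^*\epsilon^*\Aut^d_{\widetilde\sigma}$ have the same traces over all finite extensions. They therefore have the same class in the Grothendieck group (\cite{La2}, Th\'eor\`eme 1.1.2).
Reducing, we find that the class of $\Aut^d_\sbar$ is a pullback. Now $\Aut^d_\sbar$ is perverse up to shift, and $\beta^*$ preserves simple perverse sheaves up to shift. So every simple constituent of $\Aut^d_\sbar$ is a pullback. As $\beta^*$ is fully faithful, its image is closed under extensions, and the lemma follows.
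\end{proof}

\begin{theorem}\label{thm:coefficient}
For $D$ as in Lemma~\ref{lem:descent}, the unit $\cP\to P_\sigma\cP$ induces an isomorphism $R\cong c(P_\sigma\cP)$.
\end{theorem}
\begin{proof}
We claim that multiplication by the determinant gives
\begin{enumerate}
\item[(a)] isomorphisms $P^d\cP\to\delta_x^{-1}P^{d+n}\cP$ over $\Bun^+$, for all $d\geq 0$ and all $x$ in $U$;
\item[(b)] isomorphisms $R\to c(\delta_{x_0}^{-a}P^{na}\cP)$, for all large $a$.
\end{enumerate}
These are maps of constructible objects, so we may check them at $\sbar$. By Lemma~\ref{lem:descent}, applying $\beta^!$ to (a) gives the isomorphism of Lemma~\ref{lem:det}. For large $a$, twisting by $ax_0$ moves the image of $\cN_0$ into $\Bun^+$. The same two lemmas then identify the target of (b) with
$$\RHom\big(\Aut^0_\sbar,(i_{x_0}^a)^!\Aut^{na}_\sbar\big)=\RHom(\Aut^0_\sbar,\Aut^0_\sbar),$$
which is $k$ by Lemma~\ref{lem:fourier}. This proves the claim.

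Let $M=\colim_a\delta_{x_0}^{-a}P^+\cP$. It is a $P^+$-module, and $c(M)=R$ by (b). Every bundle lies in $\Bun^+$ after a large twist at $x_0$. So (a) shows that the determinant acts invertibly on the pullback of $M$ to $\Bun\times U$.
The algebra $P_\sigma$ is obtained by applying~\eqref{eq:integral}, in the category of $P^+$-modules, to the pullback of $P^+$ to $U$ with the determinant inverted. After tensoring with $M$ this localization has no effect on any term, so $P_\sigma\otimes_{P^+}M\cong M$.
On the other hand, the determinant at $x_0$ is already invertible in $P_\sigma$, so $P_\sigma\otimes_{P^+}M\cong P_\sigma\cP$. Thus $P_\sigma\cP\cong M$.
\end{proof}

\section{The global correspondence in families}\label{sec:global}

We keep the notation of section~\ref{sec:laumon}, and take $D$ as in Lemma~\ref{lem:descent}. The results of the last two sections combine into a statement of multiplicity one for sheaves.

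\begin{proposition}\label{prop:rankone}
For every smooth stack $Z$, the functor $c$ is an equivalence from the category of $P_\sigma$-modules in $\cC(Z)_R$ to $\Shv(Z)_R$. Its inverse is $\cG\mapsto P_\sigma\cP\boxtimes\cG$.
\end{proposition}
\begin{proof}
The second functor is left adjoint to the first, and the unit of the adjunction is an isomorphism by Theorem~\ref{thm:coefficient}. So it suffices to show that $c$ is conservative on $P_\sigma$-modules, and we may assume $Z$ is a scheme.
If $\cF$ is a module with $c(\cF)=0$, then $c(T_V\cF)\cong V_\sigma\boxtimes c(\cF)=0$ by Lemma~\ref{lem:eigen}. Hence $\cF=0$ by Proposition~\ref{prop:generator}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $S$ be nonempty and $\ell\neq p$ odd. For every finite set $I$, every representation $V$ of $\hG^I$ on a finite free $\Lambda$-module, and every $j$, there is an isomorphism
$$H^j_c(\Sht_{I,V})^{(n)}\;\cong\;\bigoplus_{\sbar}H^j(\Loc_\sbar,V).$$
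It is equivariant for $\Weil(U)^I$, functorial in $V$, and compatible with fusion.
\end{theorem}
\begin{proof}
Only Frobenius invariant $\sbar$ contribute to either side, by Proposition~\ref{prop:decompose}. Fix one, and put $\sigma=\sigma_\nu$ and $\sigma'=\Frob^*\sigma$. Frobenius acts on all of our constructions, so $\Phi P_\sigma\cong P_{\sigma'}\Phi$ and $\Phi\cP\cong\cP$.

The kernel $P_\sigma$ is itself a $P_\sigma$-module in $\cC(\Bun)_R$. By Proposition~\ref{prop:rankone} there is a canonical isomorphism
\begin{equation}\label{eq:rankone}
P_\sigma\cong P_\sigma\cP\boxtimes\cG.
\end{equation}
Let $g$ be the functional with kernel $\cG$. Then $P_\sigma\cF\cong P_\sigma\cP\otimes g(\cF)$ for all $\cF$, and applying $c$ gives $g(\cF)\cong c(P_\sigma\cF)$. The trace of an external product is the pairing of its two factors.
Using Lemma~\ref{lem:eigen} and Theorem~\ref{thm:coefficient}, we obtain
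$$\tr(\Phi P_\sigma)\cong g(\Phi P_\sigma\cP)\cong c(P_\sigma P_{\sigma'}\cP)\cong\OO(\sigma,\sigma')\otimes c(P_\sigma\cP)\cong\OO(\sigma,\sigma').$$
By Lemma~\ref{lem:eigen} again, it follows that
\begin{equation}\label{eq:trace}
\tr(\Phi T_VP_\sigma)\cong V_\sigma\otimes\OO(\sigma,\sigma')
\end{equation}
on $U^I$, naturally in $I$ and $V$. Each step commutes with extension of scalars in $R$, so we may take invariants and pass to the limit over $\nu$. Proposition~\ref{prop:spectral} and~\eqref{eq:loc} then give a $\Gamma^I$-equivariant isomorphism of complexes
$$H_\sbar(V)_{x_0}\cong R\Gamma(\Loc_\sbar,V).$$

We next check the partial Frobenius morphisms. The isomorphism~\eqref{eq:rankone} is the counit of an adjunction. It is therefore compatible with the isomorphisms of Lemma~\ref{lem:eigen} on both sides: on the left because it is $P_\sigma$-linear, and on the right because it is natural.
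In $g(\Phi T_VP_\sigma\cP)$, the $i$th factor of $T_V$ may be absorbed by the projector on its right. It may instead be moved past $\Phi$ and absorbed by $g$. The partial Frobenius morphism compares these two procedures.
In terms of $c(P_\sigma T_VP_{\sigma'}\cP)$, they use $P_{\sigma'}$ and $P_\sigma$ respectively. By Lemma~\ref{lem:eigen} they differ by the tautological isomorphism between $\sigma$ and $\sigma'$, which is the Weil structure on the $i$th factor of $V$ over $\Loc$.

It remains to let $D$ grow. For $D'\geq D$, the map $b:\Bun_{D'}\to\Bun_D$ is an affine bundle. The functors $b_!$ and $b^!$ commute with Hecke kernels. Moreover $b_!$ takes one Poincar\'e sheaf to the other, so $b^!$ commutes with $c$.
By Proposition~\ref{prop:rankone}, $b^!$ is an equivalence on $P_\sigma$-modules. So the unit $P_\sigma\to b^!b_!P_\sigma$ is an isomorphism of kernels. On traces, the unit of $b^!b_!$ induces the transfer along the finite \'etale map between the two stacks of shtukas.
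By Proposition~\ref{prop:spectral}, the transfer is thus an isomorphism on $\sbar$-parts. The degree of the covering is a power of $p$, so the same is true of the inclusion of the $\cJ_D$-eigenspace into the $\cJ_{D'}$-eigenspace. Lemma~\ref{lem:level} completes the proof.
\end{proof}

\begin{corollary}\label{cor:main}
Let $\sbar$ be semisimple and Frobenius invariant.
\begin{enumerate}
\item The derived ring $R\Gamma(\Loc_\sbar,\OO)$ is concentrated in degree zero and flat over $\Lambda$. It is isomorphic to the $\sbar$-part of the top derivative of the space of compactly supported $\Lambda$-valued automorphic functions unramified outside $S$.
\item Let $h=\dim H^1(\Gamma,\End\sbar)$. For all $I$ and $V$, the $\sbar$-part of $H^j_c(\Sht_{I,V})^{(n)}$ vanishes when $j<-h$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), take $I=\emptyset$. The cohomology of shtukas is then the space of compactly supported automorphic functions, placed in degree zero, and $H_\sbar$ is a summand of a free module.

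For (2), note that $\Spec\OO(\sigma_\nu,\Frob^*\sigma_\nu)$ is open in the derived vector bundle of homomorphisms between the two local systems. By semicontinuity, the obstruction space has dimension at most $h$ at every point of $\Spec R_\nu$.
So the structure sheaf is locally a Koszul complex of length at most $h$. Invariants and limits are left exact, and the claim follows from~\eqref{eq:loc}.
\end{proof}

\begin{remark}
Degree zero is the middle degree in our normalization. So (2) bounds the distance below the middle degree independently of the number of legs, although the dimension of the stack of shtukas grows without bound.
\end{remark}

\begin{remark}
Apart from the choice of $\sqrt q$, the parity of $\ell$ is used only to lift the summands of $\sbar$ in Lemma~\ref{lem:descent}. The paper~\cite{G} treats $\ell>2n$ in its main text, and the remaining odd primes more briefly in an appendix.
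It is not needed when the summands are already known to lift, for instance when they are characters.
\end{remark}

\begin{example}
Let $U=\mathbb G_m$, and let $\sbar$ be tame. The tame quotient of $\Weil(U)$ is the tame Weil group of $\FF_q((t))$, so $\Loc_\sbar$ is a component of the stack of local parameters. By~\cite{HM}, its ring of functions is the center of a block of depth zero, tensored with $\Lambda$.
In this case Corollary~\ref{cor:main} identifies a top derivative with the integral Bernstein center, just as in~\cite{H}.

On other curves the geometry is different. Take $n=2$ and $\sbar=1\oplus\chi$, where $\chi\neq1$ and $H^1(\Gamma,\chi)$ has dimension $e\geq2$. Enlarge $\FF_q$ until Frobenius acts on this space by a scalar.
The nonsplit extensions of $1$ by $\chi$ then form a locus of dimension $e-1$ in the special fiber of $\Loc_\sbar$, whose virtual dimension is zero. So $\Loc_\sbar$ is not a classical stack, and its structure sheaf has cohomology in negative degrees.
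Nevertheless, by Corollary~\ref{cor:main}, its derived global functions form an ordinary flat $\Lambda$-algebra.
\end{example}

\end{document}
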